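\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{mlemma}{Main Lemma}
\renewcommand{\thepart}{\Roman{part}}
\numberwithin{equation}{section}

\begin{document}
\title{Carleson's $\ve^2$ conjecture with one sphere per scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega^\pm\subset\R^{n+1}$ be disjoint Borel sets, and let $\ve_n(x,r)$ measure how far they are from splitting $\partial B(x,r)$ into two hemispheres. Fleschler, Tolsa and Villa proved that the set where $\int_0^1\ve_n(x,r)^2\,dr/r<\infty$ is $n$-rectifiable. We show that for $n\ge2$ it is enough to assume $\sum_k\ve_n(x,2^{-k})^2<\infty$. More generally, a lacunary sequence of radii $r_k$ has this property if and only if $n\geq 2$ and the ratios $r_k/r_{k+1}$ are bounded. Under a measure density condition, the discrete square function also characterises tangent points up to a null set.
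\end{abstract}
\maketitle

\section{Introduction}

This paper shows that, in dimension three and higher, Carleson's square function detects rectifiability even when it is sampled on a single sphere at each scale.

Carleson's coefficient $\ve(x,r)$ compares with $\pi$ the angles of the longest arcs of $\partial B(x,r)$ on the two sides of a Jordan curve. His conjecture was that, up to a set of zero length, the tangent points of the curve are those where $\int_0^1\ve(x,r)^2\,dr/r$ converges. Convergence at tangent points goes back to Bishop (see \cite{BCGJ}). The converse was proved by Jaye, Tolsa and Villa \cite{JTV}.

Fleschler, Tolsa and Villa \cite{FTV} found a version for arbitrary disjoint Borel sets $\Omega^\pm\subset\R^{n+1}$. Write $S(x,r)=\partial B(x,r)$ and, for a unit vector $\nu$, let $S^\pm(x,r;\nu)=\{w\in S(x,r):\pm(w-x)\cdot\nu>0\}$. Their coefficient is
\begin{equation}\label{eps}
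\ve_n(x,r)=\frac1{r^n}\min_{|\nu|=1}\Big[\HH^n\big(S^+(x,r;\nu)\setminus\Omega^+\big)+\HH^n\big(S^-(x,r;\nu)\setminus\Omega^-\big)\Big].
\end{equation}
A set is called $n$-rectifiable if countably many Lipschitz images of $\R^n$ cover it up to an $\HH^n$-null set.

\begin{theorem}[{\cite[Theorem A]{FTV}}]\label{ftv}
Let $n\ge1$. A Borel set on which $\int_0^1\ve_n(x,r)^2\,dr/r<\infty$ is $n$-rectifiable.
\end{theorem}

For Jones' $\beta$ numbers one passes freely between such integrals and dyadic sums, because a ball contains the smaller concentric balls. Concentric spheres are disjoint, and a discrete form of Theorem \ref{ftv} meets two obstacles.

\begin{itemize}
\item[(A)] The proofs in \cite{JTV,FTV} integrate in $r$ to obtain coefficients defined by Lebesgue measure. A sequence of spheres has measure zero, so at a given point it controls none of these.
\item[(B)] One radius does not force flatness. If $\Omega^\pm$ are the two sides of $S(0,R)$ and $r<R$, then $\ve_n(x,r)=0$ on the whole sphere $|x|^2=R^2-r^2$.
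\end{itemize}

\subsection{A discrete square function and the rectifiability result}

Our main result is the following.

\begin{theorema}\label{A}
Let $n\ge2$ and let $r_k\downarrow0$ satisfy $\sup_kr_k/r_{k+1}<\infty$. For any disjoint Borel sets $\Omega^\pm\subset\R^{n+1}$, the set
\[
\Big\{x\in\R^{n+1}:\ \sum_k\ve_n(x,r_k)^2<\infty\Big\}
\]
is $n$-rectifiable.
\end{theorema}

For $n\ge2$ this contains Theorem \ref{ftv}, which our proof does not use. Indeed, a counterexample to Theorem \ref{ftv} would contain a purely unrectifiable set $K$ of positive finite measure on which the integral is bounded (Lemma \ref{subset}). By Fubini's theorem there would be radii $r_k\in(2^{-k-1},2^{-k})$ with $\int_K\sum_k\ve_n(x,r_k)^2\,d\HH^n<\infty$.

Despite (A), we also recover information on $\Omega^\pm$ in solid balls.

\begin{coro}\label{L1}
At $\HH^n$-almost every point $x$ of the set in Theorem \ref{A}, the indicator functions of $(\Omega^\pm-x)/r$ converge in $L^1_{loc}$, as $r\to0$, to those of two complementary half-spaces whose boundary contains the origin.
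\end{coro}

One would like to include the plane, to allow sparser sequences, or to choose the radii separately at each point. All three extensions are false.

\begin{theorema}\label{B}
\begin{enumerate}
\item[(i)] Let $n=1$ and let $(r_k)$ be any sequence of radii. There are disjoint Borel sets $\Omega^\pm$ and a compact purely unrectifiable set $E$ of positive length with $\ve_1(x,r_k)=0$ for all $x\in E$ and all $k$.
\item[(ii)] Let $n\ge1$, $r_{k+1}\le r_k/2$ and $\sup_kr_k/r_{k+1}=\infty$. There is a continuous graph which is not $n$-rectifiable and whose two sides satisfy $\sum_k\ve_n(x,r_k)<\infty$ at every point of the graph.
\item[(iii)] Let $n\geq1$ and $s<n+1$. There are disjoint open sets $\Omega^\pm$, a number $\rho\in(0,1)$ and a compact set $E$ of dimension greater than $s$, such that every $x\in E$ has radii $r_k(x)\in[10\rho^k,12\rho^k]$, $k\geq0$, with $\ve_n(x,r_k(x))=0$.
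\end{enumerate}
\end{theorema}

Thus, among sequences with $r_{k+1}\le r_k/2$, the conclusion of Theorem \ref{A} holds for all pairs $\Omega^\pm$ \emph{if and only if} $n\ge2$ and the ratios $r_k/r_{k+1}$ are bounded.

\subsection{True tangents}

Suppose that $\Omega^\pm$ are open. As in \cite{FTV}, $x$ is a \emph{tangent point} of the pair if there is a unit vector $\nu$ such that, for every $a\in(0,1)$ and some $r=r(a)>0$,
\[
\{w\in B(x,r):\pm(w-x)\cdot\nu>a|w-x|\}\subset\Omega^\pm .
\]
We obtain a discrete form of Carleson's conjecture. It applies, for instance, to two-sided corkscrew open sets.

\begin{theorema}\label{C}
Let $n\ge2$ and $2\le r_k/r_{k+1}\le\Lambda<\infty$. Let $\Omega^\pm$ be disjoint open sets such that, for some $c>0$ and each choice of sign,
\begin{equation}\label{mdc}
|B(y,t)\setminus\Omega^\pm|\ge c\,t^{n+1}\qquad\text{for }y\in\partial\Omega^\pm,\ 0<t<1 .
\end{equation}
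Then the set of tangent points and the set where $\sum_k\ve_n(x,r_k)^2<\infty$ differ by an $\HH^n$-null set.
\end{theorema}

\subsection{Related literature}

Spectral versions of Carleson's coefficient are studied in \cite{AKN,FTV,FTV2}. Casey, Tolsa and Villa \cite{CTV} proved a quantitative form of the conjecture for Ahlfors regular boundaries. Power decay of the coefficients is related to $C^{1,\alpha}$ regularity in \cite{Ca,CET,TW}. The geometric criteria in these works involve a continuum of radii, and we know of no earlier discrete form of Theorem \ref{ftv}.

Several ideas below have other sources. The contrast between $n=1$ and $n\ge2$ reflects known facts on unions of spheres. Such a union has positive measure when the set of centres has dimension greater than one (see Mitsis \cite{Mi} and Oberlin \cite{Ob}), whereas the unit circles centred on a purely unrectifiable planar set of finite length cover zero area (Simon and Taylor \cite{ST}). We use only the elementary $L^2$ estimate for a fixed radius. The defect $\Delta$ of Section \ref{s:overlap} is akin to the angle in the M\"obius energy of Kusner and Sullivan \cite{KS}. The stopping time follows the scheme of David and Semmes \cite{DS} and L\'eger \cite{Le}, as do \cite{JTV,FTV}. The redistribution of mass in Lemma \ref{transport} is a standard device; compare \cite[Lemma 7.41]{To}.

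\subsection{An open question}

Theorem B of \cite{FTV} concerns tangent points under the capacity density condition, which is weaker than \eqref{mdc}, and uses a stronger, spectral coefficient. We do not know whether it has a discrete form for $n\geq2$. This seems to require a slicing theorem for spheres of one fixed radius.

\subsection{Plan of the article}

Section \ref{s:main} deduces Theorem \ref{A} from two main lemmas. The rest is divided into three steps.

\begin{itemize}
\item[\emph{Step 1.}] The hemispheres attached to two nearby points must agree where their spheres meet. This forces the two normals to be mirror images, and then the centres lie near a sphere or a hyperplane. The error is only a small power of $\ve_n$, because many spheres may pass through one point.
\item[\emph{Step 2.}] A stopping time produces a Lipschitz graph. Spheres centred on it have bounded overlap near their equators. The error in Step 1 then becomes linear in $\ve_n$, up to a summable term, and the graph captures a definite part of the set.
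\item[\emph{Step 3.}] We prove the results on tangents and construct the examples.
\end{itemize}

\section{Preliminaries}

\subsection{Notation}

We write $x=(x',x_{n+1})$ and $\pi(x)=x'$, and say that $x$ lies \emph{over} $Q\subset\R^n$ if $x'\in Q$. Lebesgue measure is $|\cdot|$. A measure has \emph{growth} $C_0$ if $\mu(B(x,t))\le C_0t^n$ for all balls. When we dilate by a factor $t$, we multiply measures by $t^n$, which preserves growth. We put $\sigma_r=\HH^n|_{S(0,r)}$ and $\phi_t=|B(0,t)|^{-1}\one_{B(0,t)}$. A \emph{coupling} of two measures is a measure on the product space having them as marginals.

By Fubini's theorem, the bracket in \eqref{eps} is Borel in $(x,r)$. It is continuous in $\nu$. Hence $\ve_n$ is Borel, and for each $r$ a minimising normal can be chosen as a Borel function of $x$.

Until Section \ref{s:ex} we assume $n\ge2$.

\begin{lemma}\label{subset}
A Borel set which is not $n$-rectifiable contains a compact purely $n$-unrectifiable set $K$ with $0<\HH^n(K)<\infty$.
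\end{lemma}

This is classical for sets of $\sigma$-finite measure \cite[Chapter 15]{Ma1}. For other sets it is due to De Lellis and Fleschler \cite[Theorem 1.1]{DLF}, and it is used in the same way in \cite{FTV}.

\subsection{Energies}

Let $I(m)=\iint|x-y|^{-1}\,dm(x)\,dm(y)$. If $m$ is a compactly supported signed measure with $I(|m|)<\infty$, then $I(m)=c_n\int|\widehat m|^2|\xi|^{-n}\,d\xi$. Also $|\widehat{\sigma_r}(\xi)|^2\lesssim r^n|\xi|^{-n}$. See \cite[Chapter 3]{Ma2} for both facts. By Plancherel's theorem,
\begin{equation}\label{L2}
\|\sigma_r*m\|_2^2\lesssim r^nI(m).
\end{equation}

\begin{lemma}\label{energy}
Let $\mu,\tilde\mu$ be compactly supported, with growth $C_0$ and the same mass, at most $1$. For every Borel set $A$ and every coupling $\gamma$ of $\mu$ and $\tilde\mu$,
\[
I(\mu|_A)\lesssim_{C_0}\mu(A)^{2-1/n},\qquad I(\mu-\tilde\mu)\lesssim_{C_0}\int|x-y|^{1/2}\,d\gamma(x,y).
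\]
\end{lemma}

\begin{proof}
We have $\int_A|x-y|^{-1}d\mu(y)\lesssim t^{n-1}+\mu(A)/t$. The choice $t=\mu(A)^{1/n}$ gives the first bound.

For $0<a\le b$ we have $a^{-1}-b^{-1}\le(b-a)^{1/2}a^{-3/2}$. Since $n>3/2$, the potential $U=|\cdot|^{-1}*(\mu-\tilde\mu)$ therefore satisfies $|U(x)-U(y)|\lesssim|x-y|^{1/2}$. Finally, $I(\mu-\tilde\mu)=\int(U(x)-U(y))\,d\gamma$.
\end{proof}

\section{The two Main Lemmas and the proof of Theorem \ref{A}}\label{s:main}

In both lemmas $\Omega^\pm$ are arbitrary disjoint Borel sets. The first involves a single radius.

\begin{mlemma}\label{M1}
Given $\Lambda>1$ and $\tau\in(0,1)$, there are $R_0,C>1$ with the following property. Let $\mu$ have growth $1$ and be carried by a Borel set $E\subset B(0,1)$, with $\mu(E)\ge\tau$. Let $r\in[R_0,\Lambda R_0]$ and $0<\delta<1$, and suppose that $\ve_n(x,r)\le\delta$ on $E$. Then at least half of the mass of $\mu$ lies within distance $C\delta^{1/3}$ of a hyperplane, or of a sphere of radius at least $1/C$.
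\end{mlemma}

\begin{mlemma}\label{M2}
Given $\Lambda>1$ and $c_1\in(0,1)$, there is $\delta>0$ with the following property. Let $\mu$ have growth $1$ and be carried by a Borel set $E\subset[0,1)^n\times[-\delta,\delta]$, with $\mu(E)\ge c_1$. Let $\mathcal R$ be a countable set of radii which meets $[t,\Lambda t]$ for all $0<t\le1/\delta$, and suppose that
\[
\sum_{r\in\mathcal R}\ve_n(x,r)^2\le\delta^2\qquad\text{for all }x\in E.
\]
Then $\mu(\Gamma)\ge c_1/2$ for some Lipschitz graph $\Gamma$.
\end{mlemma}

\begin{proof}[Proof of Theorem \ref{A} using the Main Lemmas]
Let $\Lambda=\sup_k r_k/r_{k+1}$. If the theorem fails, Lemma \ref{subset} gives a purely unrectifiable set $K$ of positive finite measure on which the series converges. The upper density of a set of finite $\HH^n$ measure is positive and finite at almost all of its points \cite[Chapter 6]{Ma1}. Using this and Egorov's theorem, we shrink $K$ so that the series converges uniformly on $K$ and a multiple $\mu$ of $\HH^n|_K$ has growth $1$. There are then $\tau>0$ and arbitrarily small balls $B$ with $\mu(B)\ge\tau\operatorname{rad}(B)^n$.

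Fix a small $s>0$, take such a ball and rescale it to $B(0,1)$. If $B$ was small enough, Main Lemma \ref{M1} shows that mass at least $\tau/2$ lies within $s^2$ of a hyperplane or a sphere of radius at least $1/C$. We cover this mass by $Cs^{-n}$ balls of radius $s$. One of them contains a part $E$ of mass at least $c_1(3s)^n$, where $c_1$ does not depend on $s$. The set $E$ lies within $Cs^2$ of a hyperplane.

After a dilation by $1/(3s)$ and a rigid motion, $E\subset[0,1)^n\times[-Cs,Cs]$ and $E$ has mass at least $c_1$. Let $\delta$ be given by Main Lemma \ref{M2}. We choose $s$ with $Cs\le\delta$. We then take $B$ so small that the rescaled radii not exceeding $\Lambda/\delta$ satisfy the hypotheses on $\mathcal R$. It follows that $K$ meets a Lipschitz graph in positive measure, a contradiction.
\end{proof}

\part{Geometry at one scale}

\section{Overlapping hemispheres}\label{s:overlap}

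Throughout Part I, $\mu,E,r,\delta$ are as in Main Lemma \ref{M1}, and constants depend on $n,\Lambda,\tau$. The $t$-neighbourhood of a line has $\mu$-measure at most $C_nt^{n-1}$. So we can fix $t_0=t_0(n,\tau)\in(0,1)$ such that
\begin{equation}\label{tube}
\text{the $2t_0$-neighbourhood of any line has $\mu$-measure at most }\tau/100.
\end{equation}
We set $R_0=100/t_0$. In particular $r\approx1$.

Let $\nu_x$ be a Borel choice of minimising normal for $\ve_n(x,r)$. Put $S_x=S(x,r)$ and $S_x^\pm=S^\pm(x,r;\nu_x)$. The \emph{belt} of $x$ is the set $\{w\in S_x:|(w-x)\cdot\nu_x|<1\}$.

We call $(x,y)\in E\times E$ \emph{transversal} if $\dist(y,x+\R\nu_x)\ge t_0$. For such a pair we define
\[
\kappa_{xy}=\frac{(y-x)\cdot\nu_x}{|y-x|^2},\qquad \Delta(x,y)=\big|\nu_y-\nu_x+2\kappa_{xy}(y-x)\big| .
\]
Thus $\Delta(x,y)$ is the distance from $\nu_y$ to the reflection of $\nu_x$ in $(y-x)^\perp$. For other pairs we put $\Delta(x,y)=0$.

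\begin{lemma}\label{two}
Let $(x,y)$ be transversal, and let $D$ be the part of $(S_x^+\cap S_y^-)\cup(S_x^-\cap S_y^+)$ in the belt of $x$. Then $\Delta(x,y)\lesssim\HH^{n-1}(D)$.
\end{lemma}

\begin{proof}
The set $\Sigma=S_x\cap S_y$ is an $(n-1)$-sphere of radius at least $r/2$, centred at $(x+y)/2$, in the hyperplane which bisects $[x,y]$. Let $v$ be the reflection of $\nu_y$ in $(y-x)^\perp$. Then
\[
\Delta(x,y)=|v-\nu_x|,\qquad (w-y)\cdot\nu_y=(w-x)\cdot v\quad\text{for }w\in\Sigma.
\]

The component of $\nu_x$ orthogonal to $y-x$ has length at least $t_0/2$. So on $\Sigma$ the function $(w-x)\cdot\nu_x$ is a height function of amplitude at least $rt_0/4\ge25$, plus a constant of modulus at most $1$. Its zero set $Z$ is an $(n-2)$-sphere of radius at least $r/4$, that is, two points if $n=2$. The function changes sign where a meridian of $\Sigma$ crosses $Z$.

On the other hand, for $w\in Z$ the function $(\,\cdot-x)\cdot v$ keeps its sign within distance $|(w-x)\cdot v|$ of $w$. So the meridian through $w$ contains an arc of $D$ which ends at $w$ and has length $\gtrsim|(w-x)\cdot v|$. Hence
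\[
\HH^{n-1}(D)\gtrsim\int_Z|(w-x)\cdot v|\,d\HH^{n-2}(w).
\]

The set $Z-x$ is a sphere of radius $\approx1$ in an affine hyperplane of $\nu_x^\perp$. The distance from this hyperplane to the origin is between $t_0/2$ and $r$. Therefore the last integral is comparable to the length of the projection of $v$ onto $\nu_x^\perp$. This proves the lemma unless $v$ is very close to $-\nu_x$. In that case $D$ contains most of the part of $\Sigma$ in the belt, and $\HH^{n-1}(D)\gtrsim1$.
\end{proof}

The set $D$ is null in both spheres, so the hypothesis on $\ve_n$ says nothing about an individual pair. We have to average, and this requires some control on the overlap of the spheres.

Let $W$ be open. We say that $\mu$ is \emph{$(K,h)$-spread on $W$} if there are a compactly supported measure $\tilde\mu$, whose growth is a fixed large dimensional constant, and a coupling $\gamma$ of $\mu$ and $\tilde\mu$, such that
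\[
\sigma_r*\tilde\mu\le K\ \text{ a.e. on }W,\qquad\int|x-y|^{1/2}\,d\gamma\le h .
\]
Since $\sigma_r*\phi_t\lesssim1/t$, the choice $\tilde\mu=\mu*\phi_t$ with $t=\delta^{2/3}$ shows that
\begin{equation}\label{crude}
\mu\text{ is always }(C\delta^{-2/3},\delta^{1/3})\text{-spread on }\R^{n+1}.
\end{equation}

\begin{lemma}\label{overlap}
Let $G\subset E$ be Borel, and let $W$ be an open set containing the belts of all points of $G$. Suppose that $\mu$ is $(K,h)$-spread on $W$. Put
\[
T(y)=\int_G\Delta(x,y)\,d\mu(x),\qquad\zeta=K\int\ve_n(x,r)\,d\mu(x)+h .
\]
Then $\int T\,d\mu\lesssim\zeta$. Moreover, if $\lambda\ge CK\delta$ with $C$ large enough, then
\[
\mu(\{T>\lambda\})\lesssim\lambda^{-2n}\zeta^n .
\]
\end{lemma}

\begin{proof}
For Borel $A\subset E$, let $\rho_A^\pm=\int_A\HH^n|_{S_x^\pm}\,d\mu(x)$, and let $\rho_A=\rho_A^++\rho_A^-=\sigma_r*(\mu|_A)$. By \eqref{L2} and Lemma \ref{energy}, these measures are $L^2$ functions, and
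\begin{equation}\label{rhoA}
\|\rho_A\|_2\lesssim\mu(A)^{1-1/(2n)}.
\end{equation}
Put $b_A=\rho_A^+\one_{(\Omega^+)^c}+\rho_A^-\one_{(\Omega^-)^c}$. Then $b_A\le\rho_A$ and $\int b_A=r^n\int_A\ve_n(x,r)\,d\mu$. We claim that
\begin{equation}\label{bil}
\int_AT\,d\mu\lesssim\int_W(\rho_G^+\rho_A^-+\rho_G^-\rho_A^+)\le\int_W(b_G\rho_A+\rho_Gb_A).
\end{equation}
The second inequality holds because every point lies outside $\Omega^+$ or outside $\Omega^-$.

For the first, note that $\HH^n|_{S_x}*\phi_t$ is a function of $|w-x|$, which is an approximate identity at $r$ as $t\to0$. If $x\ne y$ and $g$ is continuous with compact support, the coarea formula gives
\[
\lim_{t\to0}\int g\,(\HH^n|_{S_x}*\phi_t)(\HH^n|_{S_y}*\phi_t)=\frac1{\sin\vartheta}\int_{S_x\cap S_y}g\,d\HH^{n-1},
\]
where $\vartheta$ is the angle between the spheres. We apply this to functions $0\le g\le1$ supported in the open set $\{w\in W:(w-x)\cdot\nu_x>0>(w-y)\cdot\nu_y\}$. We get
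\[
\liminf_{t\to0}\int_W(\HH^n|_{S^+_x}*\phi_t)(\HH^n|_{S^-_y}*\phi_t)\ge\HH^{n-1}(S_x^+\cap S_y^-\cap W).
\]
Now integrate over $G\times A$. By Fatou's lemma and the $L^2$ convergence of $\rho_G^+*\phi_t$ and $\rho_A^-*\phi_t$, the integral of the right side is at most $\int_W\rho_G^+\rho_A^-$. The same holds with the signs reversed, so Lemma \ref{two} gives \eqref{bil}.

Let $e=\sigma_r*(\mu-\tilde\mu)$. Then $\|e\|_2^2\lesssim h$ by \eqref{L2} and Lemma \ref{energy}, and $\rho_E\le K+|e|$ on $W$. Considering separately the points where $\rho_E\le2K$ and the others, we find that $b_E\rho_E\le2Kb_E+4e^2$ on $W$. Thus
\[
\int_Wb_E^2\le\int_Wb_E\rho_E\lesssim\zeta .
\]
The first assertion follows from \eqref{bil} with $A=E$.

For the second, let $A=\{T>\lambda\}$. By \eqref{bil} and \eqref{rhoA},
\begin{align*}
\lambda\mu(A)&\lesssim\|b_E\|_{L^2(W)}\|\rho_A\|_2+K\|b_A\|_1+\|e\|_2\|\rho_A\|_2\\
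&\lesssim\zeta^{1/2}\mu(A)^{1-1/(2n)}+K\delta\mu(A).
\end{align*}
The last term is absorbed by the left side.
\end{proof}

In particular, \eqref{crude} gives
\begin{equation}\label{third}
\iint\Delta\,d\mu\,d\mu\lesssim\delta^{1/3}.
\end{equation}

\section{Finding a sphere}

\subsection{The general case}

\begin{lemma}\label{three}
Let $(x_0,y)$ and $(x_1,y)$ be transversal, and let the triangle $x_0x_1y$ have area at least $t_0^2/2$. Suppose that, for some $\kappa\in\R$,
\[
\Delta(x_0,y)+\Delta(x_1,y)+|\nu_{x_1}-\nu_{x_0}+2\kappa(x_1-x_0)|\le\eta .
\]
Then $|q(y)|+|\nu_y-\nabla q(y)|\lesssim\eta$, where
\begin{equation}\label{q}
q(w)=(w-x_0)\cdot\nu_{x_0}-\kappa|w-x_0|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Eliminating the normals from the three relations, we get
\[
|(\kappa_{x_0y}-\kappa)(y-x_0)-(\kappa_{x_1y}-\kappa)(y-x_1)|\le\eta/2 .
\]
The wedge product with $y-x_1$ gives $|\kappa_{x_0y}-\kappa|\lesssim\eta$. It remains to note that $q(y)=(\kappa_{x_0y}-\kappa)|y-x_0|^2$ and $\nabla q(y)=\nu_{x_0}-2\kappa(y-x_0)$.
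\end{proof}

\begin{lemma}\label{sphere}
Let $G\subset E$ be Borel, with $\mu(G)\ge\tau/2$ and $\int_G\int_G\Delta\,d\mu\,d\mu\le\eta$. Then there are a polynomial $q$ of the form \eqref{q}, with $x_0\in G$ and $|\kappa|\le1/t_0$, and a Borel set $G'\subset G$ with $\mu(G')\ge\mu(G)/2$, such that
\[
|q(y)|+|\nu_y-\nabla q(y)|\lesssim\eta\qquad\text{for }y\in G'.
\]
\end{lemma}

\begin{proof}
By Chebyshev's inequality, all $x\in G$ outside a set of measure $\tau/100$ satisfy $\int_G\Delta(x,y)\,d\mu(y)\lesssim\eta$. Choose such a point $x_0$. By \eqref{tube} and Chebyshev's inequality, we can choose another one, $x_1$, with $(x_0,x_1)$ transversal and $\Delta(x_0,x_1)\lesssim\eta$. Put $\kappa=\kappa_{x_0x_1}$.

Remove from $G$ the $t_0$-neighbourhoods of the two lines $x_i+\R\nu_{x_i}$ and of the line through $x_0$ and $x_1$. Remove also the two sets where $\Delta(x_i,\cdot)>C\eta$. For $C$ large we lose measure at most $\tau/20$, and Lemma \ref{three} applies to all the remaining points.
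\end{proof}

\begin{proof}[Proof of Main Lemma \ref{M1}]
Apply Lemma \ref{sphere} to $G=E$ and use \eqref{third}. The set $\{q=0\}$ is a hyperplane or a sphere of radius $1/(2|\kappa|)$. In both cases $\dist(y,\{q=0\})\le2|q(y)|$.
\end{proof}

\subsection{The flat case}

Assume now, in addition, that there is an affine function $L$ on $\R^n$ with
\begin{equation}\label{slab}
|\nabla L|\le1/10,\qquad|y_{n+1}-L(y')|\le\theta\quad\text{for }y\in E.
\end{equation}
Here $\theta$ and $\delta$ are small in terms of $n,\Lambda,\tau$. Put $\beta=\int|y_{n+1}-L(y')|\,d\mu\le\theta$.

If $\mu(G)\ge\tau/4$ and $p$ is a polynomial of degree at most $2$ on $\R^n$, then
\begin{equation}\label{remez}
\|p\|:=\sup_{B(0,2)}|p|\lesssim\int_G|p(y')|\,d\mu(y).
\end{equation}
Indeed, the mass over a cube of side $\theta$ is at most $C\theta^n$. So, if $\|p\|=1$, the mass over $\{|p|\le t\}$ is at most $C|\{|p|\le t+C\theta\}\cap B(0,2)|$. By compactness of the set of such polynomials, this is less than $\tau/8$ when $t$ and $\theta$ are small.

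\begin{lemma}\label{flat}
There are a Borel set $G\subset E$ and a polynomial $q$ of the form \eqref{q} with the following properties. Put $T(y)=\int_G\Delta(x,y)\,d\mu(x)$ and $\eta=\int T\,d\mu\lesssim\delta^{1/3}$.
\begin{enumerate}
\item[(a)] The belts of the points of $G$ lie in $W_0=\{|w_{n+1}|<r/2\}$.
\item[(b)] On $B(0,1)$ we have $|\partial_{n+1}q|\ge1/2$ and
\[
|\kappa|+|\nabla'q+\partial_{n+1}q\,\nabla L|\lesssim\beta+\eta,
\]
where $\nabla'$ is the gradient in the first $n$ variables.
\item[(c)] For every $y\in E$, $\ |q(y)|+|\nu_y-\nabla q(y)|\lesssim T(y)+\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{sphere}, applied to $E$, gives a polynomial $q_0$ and a set $G$ with $\mu(G)\ge\tau/2$ on which $|q_0(x)|+|\nu_x-\nabla q_0(x)|\lesssim\delta^{1/3}$. By \eqref{remez}, the polynomial $q_0(z,L(z))$ has norm $\lesssim\theta+\delta^{1/3}$. Taking its gradient, we find that $|\nu_x'+(\nu_x)_{n+1}\nabla L|\lesssim\theta+\delta^{1/3}$ on $G$. Hence
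\begin{equation}\label{vert}
\min_\pm|\nu_x\pm e_{n+1}|\le1/5\qquad\text{for }x\in G.
\end{equation}
On the belt of such a point $|w_{n+1}|\le2+r/5$, which proves (a).

Apply Lemma \ref{sphere} again, now to $G$ and $\eta$. We obtain $q$ and $G'$, with $\mu(G')\ge\tau/4$. By \eqref{remez} on $G'$, the polynomial $q(z,L(z))$ has norm $\lesssim\beta+\eta$. Its quadratic part is $-\kappa(|z|^2+(\nabla L\cdot z)^2)$, so $|\kappa|\lesssim\beta+\eta$. The rest of (b) follows from the bound on its gradient, from $\nabla q=\nu_{x_0}+O(|\kappa|)$ and from \eqref{vert}.

Fix $y\in E$. The set of $x\in G'$ with $\Delta(x,y)\le100\,T(y)/\tau$ has measure at least $\tau/5$. By \eqref{tube}, it contains a point $y_0$ with $|y_0-y|\ge2t_0$, and a point $y_1$ at distance at least $2t_0$ from the line through $y$ and $y_0$. By \eqref{slab} and \eqref{vert}, $|(y-y_i)\cdot\nu_{y_i}|\le\frac25|y-y_i|$. So both pairs $(y_i,y)$ are transversal. Moreover,
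\[
\nu_{y_1}-\nu_{y_0}=\nabla q(y_1)-\nabla q(y_0)+O(\eta)=-2\kappa(y_1-y_0)+O(\eta).
\]
Lemma \ref{three} gives the bound in (c) for the polynomial $(w-y_0)\cdot\nu_{y_0}-\kappa|w-y_0|^2$. Since $y_0\in G'$, this polynomial differs from $q$ by an affine function with coefficients $O(\eta)$.
\end{proof}

\part{Stopping time arguments}

\section{Construction of the Lipschitz graph}

In this part we prove Main Lemma \ref{M2}. Constants depend on $n,\Lambda,c_1$, and those written $C_M$ also depend on $M$. We choose, in this order, a large integer $M>\Lambda$ and small numbers $\theta<1/M$, $\lambda$ and $\delta$.

Part I will be used with $\tau=(10n)^{-n}c_1/4$. Put $\ell_k=M^{-k}$ and choose
\[
s_k\in\mathcal R\cap[10nR_0\ell_k,\,10n\Lambda R_0\ell_k],\qquad k\ge0 .
\]
These radii are distinct because $M>\Lambda$. The cubes of generation $k$ are the half-open cubes of the grid $\ell_k\mathbb Z^n$. We write $z_Q$ for the centre of $Q$, $\ell(Q)$ for its side and $tQ$ for its concentric dilate.

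\subsection{The tree}

We construct Borel sets $E=E_0\supset E_1\supset\cdots$ and families $\TT_k$ of cubes of generation $k$, with $E_k$ lying over the union of $\TT_k$. For $R\in\TT_k$ let $E_R=E_k\cap\pi^{-1}(7R)$. Each such $R$ will carry an affine function $L_R$, and we require that
\begin{equation}\label{tree}
|\nabla L_R|\le\tfrac1{10},\quad|x_{n+1}-L_R(x')|\le\theta\ell_k\ \text{ on }E_R,\quad\mu(E_k\cap\pi^{-1}R)\ge\tfrac{c_1}4|R| .
\end{equation}
By the growth of $\mu$, this implies
\[
\beta_R:=\ell_k^{-n-1}\int_{E_R}|x_{n+1}-L_R(x')|\,d\mu\lesssim\theta .
\]
We start with the single cube $Q_0=[0,1)^n$ and $L_{Q_0}=0$, so that $\beta_{Q_0}\lesssim\delta$.

Suppose that generation $k$ has been constructed, and let $R\in\TT_k$. Let $B_R$ be the ball with centre $(z_R,L_R(z_R))$ and radius $10n\ell_k$. Rescale $B_R$ to the unit ball and apply Lemma \ref{flat} to $\mu|_{E_R}$ and the radius $s_k$. In the original coordinates we obtain a function $T_R$, a number $\eta_R\lesssim\delta^{1/3}$ and a polynomial $q_R$, with $|\partial_{n+1}q_R|\ge1/2$ on $B_R$, such that
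\[
\int_{E_R}T_R\,d\mu\lesssim\eta_R|R|,\quad|q_R|\lesssim(T_R+\eta_R)\ell_k\ \text{ on }E_R,\quad|\nabla^2q_R|\lesssim\frac{\beta_R+\eta_R}{\ell_k}.
\]

For each child $Q$ of $R$, take the first order Taylor polynomial of $q_R$ at $(z_Q,L_R(z_Q))$. Its zero set is the graph of an affine function $L_Q$. By Lemma \ref{flat}(b),
\begin{equation}\label{slopes}
|\nabla L_Q-\nabla L_R|\lesssim\theta .
\end{equation}
Since $\theta<1/M$, the points $x\in E_k$ over $7Q$ are within $C\ell_{k+1}$ of $(z_Q,L_R(z_Q))$. So they have total mass $\lesssim|Q|$, and they satisfy
\begin{equation}\label{child}
|x_{n+1}-L_Q(x')|\lesssim(T_R(x)+\eta_R)\,\ell_k+M^{-1}\beta_R\,\ell_{k+1}.
\end{equation}

We discard three kinds of points.
\begin{itemize}
\item The \emph{far} points are those of $F_R=\{x\in E_R:T_R(x)>\lambda\}$. Put $E_k'=E_k\setminus\bigcup_{R\in\TT_k}F_R$.
\item A child $Q$ has \emph{low density}, $Q\in\mathrm{LD}$, if $\mu(E_k'\cap\pi^{-1}Q)<\frac{c_1}4|Q|$.
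\item A child $Q\notin\mathrm{LD}$ has \emph{big angle}, $Q\in\mathrm{BA}$, if $|\nabla L_Q|>1/10$.
\end{itemize}
The remaining children of the cubes of $\TT_k$ form $\TT_{k+1}$, and $E_{k+1}$ is the part of $E_k'$ over them. For $x\in E_k'$, the bound in \eqref{child} is at most $C(M\lambda+M\delta^{1/3}+\theta/M)\ell_{k+1}\le\theta\ell_{k+1}$. So \eqref{tree} holds in generation $k+1$.

Let $\TT=\bigcup_k\TT_k$. Integrating \eqref{child} gives $\beta_Q\le C_M\eta_R+CM^{-1}\beta_R$. For $M$ large it follows that
\[
\sum_{Q\in\TT_{k+1}}\beta_Q^2|Q|\le\sum_{R\in\TT_k}\big(C_M\eta_R^2+\tfrac12\beta_R^2\big)|R| .
\]
Summing over $k$, we obtain
\begin{equation}\label{betasum}
\sum_{Q\in\TT}\beta_Q^2|Q|\le C\delta^2+C_M\sum_{R\in\TT}\eta_R^2|R| .
\end{equation}

\subsection{The graph}

\begin{lemma}\label{graph}
There is a compactly supported $\frac12$-Lipschitz function $f$ on $\R^n$ such that $|f-L_Q|\le C_M\theta\,\ell(Q)$ on $2Q$ for all $Q\in\TT$, and
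\[
\|\nabla f\|_2^2\le C_M\sum_{Q\in\TT}\beta_Q^2|Q| .
\]
\end{lemma}

\begin{proof}
Let $\psi_Q$ be rescaled copies of a smooth bump function, with $\one_{3Q}\le\psi_Q\le\one_{4Q}$. On the union of the cubes $3Q$, $Q\in\TT_k$, define
\[
A_k=\sum_{Q\in\TT_k}\psi_QL_Q\Big/\sum_{Q\in\TT_k}\psi_Q .
\]
If $Q,Q'\in\TT_k$ and $3Q$ meets $4Q'$, then $Q'\subset7Q$. We apply \eqref{remez}, rescaled, to $L_Q-L_{Q'}$ and the set $E_k\cap\pi^{-1}Q'$. This gives $|L_Q-L_{Q'}|\lesssim(\beta_Q+\beta_{Q'})\ell_k$ on $7Q$. In the same way, if $R$ is the parent of $Q$, then $|L_Q-L_R|\le C_M(\beta_Q+\beta_R)\ell_k$ on $7Q$.

Put $\omega_k=\sum_{Q\in\TT_k\cup\TT_{k-1}}\beta_Q\one_{4Q}\lesssim\theta$ for $k\geq1$. Since $3Q\subset2R$, we get on $3Q$
\[
|\nabla^m(A_k-L_Q)|+|\nabla^m(A_k-A_{k-1})|\le C_M\ell_k^{1-m}\omega_k,\qquad m=0,1,2.
\]
Choose smooth functions $\chi_k$, equal to $1$ near $\bigcup_{\TT_k}2Q$ and supported in the interior of $\bigcup_{\TT_k}3Q$, with $|\nabla^m\chi_k|\lesssim\ell_k^{-m}$. Then $g_k=\chi_k(A_k-A_{k-1})$ satisfies $|\nabla^mg_k|\le C_M\ell_k^{1-m}\omega_k$. Set $f_k=g_1+\dots+g_k$ and $f=\lim_k f_k$.

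Recall that $A_0=0$. By induction, $f_k=A_k$ near $\bigcup_{\TT_k}2Q$. Hence $f_k=A_{k-1}+g_k$ near the support of $\chi_k$, and $f_k=f_{k-1}$ off this support. It follows that $|\nabla f_k|\le\frac1{10}+C_M\theta\le\frac12$. The bound on $f-L_Q$ follows from $|f-f_k|\le C_M\theta\ell_k$.

Finally, for $j\le k$ an integration by parts gives
\[
\Big|\int\nabla g_j\cdot\nabla g_k\Big|\le C_MM^{j-k}\|\omega_j\|_2\|\omega_k\|_2 .
\]
Thus $\|\nabla f\|_2^2\le C_M\sum_k\|\omega_k\|_2^2$, which is the last assertion.
\end{proof}

Let $\Gamma$ be the graph of $f$. By \eqref{tree} and Lemma \ref{graph}, $\bigcap_kE_k\subset\Gamma$.

\section{Small measure of the discarded points}

Put $d(x)=\ell_j$ for $x\in E_j\setminus E_{j+1}$, and $d(x)=0$ on $\bigcap_jE_j$. For $R\in\TT_k$ define
\[
a_R=\frac1{|R|}\int_{E_R}\ve_n(x,s_k)\,d\mu,\qquad h_R=\frac1{|R|}\int_{E_R}\Big(\frac{d(x)}{\ell_k}\Big)^{1/2}d\mu,
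\]
and $\zeta_R=\min(\delta^{1/3},a_R+h_R)$. The next lemma is the linear estimate announced in the introduction.

\begin{lemma}\label{transport}
For $R\in\TT$ we have $\eta_R\lesssim\zeta_R$ and $\mu(F_R)\lesssim\lambda^{-2n}\zeta_R^2|R|$.
\end{lemma}

\begin{proof}
The bounds with $\delta^{1/3}$ in place of $\zeta_R$ follow from Lemma \ref{overlap} and \eqref{crude}, since $\lambda\gg\delta^{1/3}$ and $n\ge2$. This settles the case $a_R+h_R\ge\delta^{1/3}$. In the other case we move the mass to $\Gamma$.

Let $R\in\TT_k$ and fix $N>k$. For $k\le j<N$ and $Q\in\TT_j$ with $Q\subset7R$, let $X_Q$ be the part of $E_j\setminus E_{j+1}$ over $Q$. For $j=N$ let $X_Q$ be the part of $E_N$ over $Q$. These finitely many sets partition $E_R$. For $Q$ of generation $j$,
\[
\sum_{Q'\subset Q}\mu(X_{Q'})=\mu(E_j\cap\pi^{-1}Q)\le C_0|Q|,
\]
where $C_0$ is a dimensional constant. So, starting from the smallest cubes, we can choose pairwise disjoint sets $U_Q\subset Q$ with $C_0|U_Q|=\mu(X_Q)$.

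Let $\tilde\mu$ be the lift to $\Gamma$ of $C_0$ times Lebesgue measure on $\bigcup_QU_Q$. It has growth bounded by a dimensional constant. We couple $\mu|_{X_Q}$ with the part of $\tilde\mu$ over $U_Q$. By \eqref{tree} and Lemma \ref{graph}, this moves each point $x$ by at most $C\max(d(x),\ell_N)$.

Now rescale $B_R$ to the unit ball, and keep the same names for the rescaled objects. The radius $s_k$ becomes $r\ge100$, and the part of $\Gamma$ over $7R$ lies in $B(0,1)$. Let $w\in W_0$ satisfy $\big||w|-r\big|\le2$. Then $|w'|\ge0.8r$. For almost every $z\in7R$, the derivative of $z\mapsto|w-(z,f(z))|$ in the direction $-w'/|w'|$ is at least
\[
\frac{0.8r-1-\frac12(\frac r2+1)}{r+3}\ge\frac12 .
\]
By Fubini's theorem, $\tilde\mu(\{y:\big||y-w|-r\big|<t\})\lesssim t$ for $0<t<1$. For the other points $w\in W_0$ this measure is zero. Hence $\sigma_r*\phi_t*\tilde\mu\lesssim1$ on $W_0$, and so $\sigma_r*\tilde\mu\lesssim1$ almost everywhere on $W_0$.

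We have shown that $\mu|_{E_R}$, rescaled, is $(C,Ch_R+CM^{(k-N)/2})$-spread on $W_0$. By Lemma \ref{flat}(a) we may apply Lemma \ref{overlap}. Letting $N\to\infty$, we obtain $\eta_R\lesssim a_R+h_R$ and $\mu(F_R)\lesssim\lambda^{-2n}(a_R+h_R)^n|R|$. This suffices, since $a_R+h_R\le1$ and $n\ge2$.
\end{proof}

\begin{lemma}\label{sum}
$\sum_{R\in\TT}\zeta_R^2|R|\lesssim\delta^{1/3}$.
\end{lemma}

\begin{proof}
The sets $E_R$, $R\in\TT_k$, have bounded overlap, and $\mu(E_R)\lesssim|R|$. Therefore
\begin{gather*}
\sum_Ra_R^2|R|\lesssim\int\sum_k\ve_n(x,s_k)^2\,d\mu\lesssim\delta^2,\\
\sum_Rh_R|R|\lesssim\int\sum_{k:\,\ell_k\ge d(x)}\Big(\frac{d(x)}{\ell_k}\Big)^{1/2}d\mu\lesssim1 .
\end{gather*}
It remains to note that $\zeta_R^2\le2a_R^2+2\delta^{1/3}h_R$.
\end{proof}

\begin{proof}[Proof of Main Lemma \ref{M2}]
By Lemmas \ref{transport} and \ref{sum}, the far points have total mass $\lesssim\lambda^{-2n}\delta^{1/3}$.

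The cubes of $\mathrm{LD}\cup\mathrm{BA}$, of all generations, are pairwise disjoint subsets of $Q_0$. So the low density condition discards mass at most $c_1/4$.

Let $Q\in\mathrm{BA}$ have parent $R$. By \eqref{slopes}, $|\nabla L_R|\ge\frac1{10}-C\theta$. By Lemma \ref{graph} and the divergence theorem, the mean of $\nabla f$ over $Q$ is within $C_M\theta$ of $\nabla L_R$. Hence $|Q|\lesssim\int_Q|\nabla f|^2$. The mass discarded with $Q$ is $\lesssim|Q|$. By Lemma \ref{graph}, \eqref{betasum} and Lemmas \ref{transport} and \ref{sum}, the big angle condition discards mass at most
\[
C\|\nabla f\|_2^2\le C_M\Big(\delta^2+\sum_{R\in\TT}\zeta_R^2|R|\Big)\le C_M\delta^{1/3}.
\]
For $\delta$ small we conclude that $\mu(\Gamma)\ge\mu(\bigcap_kE_k)\ge c_1/2$.
\end{proof}

\part{Tangents and examples}

\section{Existence of tangents}

\begin{proof}[Proof of Corollary \ref{L1}]
By Theorem \ref{A} and Egorov's theorem, it is enough to consider a compact subset $K$ of a $C^1$ hypersurface $\Gamma$ on which $\ve_n(\cdot,r_k)\to0$ uniformly, and a density point $x$ of $K$ in $\Gamma$. Assume that $x=0$ and that $\Gamma$ is horizontal there. Let $K_k,\Gamma_k,\Omega_k^\pm$ be the dilates of $K,\Gamma,\Omega^\pm$ by $1/r_k$. In $B(0,3)$, the graphs $\Gamma_k$ converge in $C^1$ to $\{y_{n+1}=0\}$, and the measure of $\Gamma_k\setminus K_k$ tends to zero.

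Let $B$ be a ball of radius $1/R_0$ centred in the horizontal disc of radius $2$. After dilating by $R_0$, we apply Lemma \ref{flat} to a fixed multiple of $\HH^n|_{K_k\cap B}$, with $L=0$, $r=R_0$ and $\tau$ a dimensional constant. Here $\beta$ and $\eta$ tend to zero as $k\to\infty$. Let $\nu_y$ be the minimising normal for $S(y,1)$. Parts (b) and (c) of the lemma give signs $\iota_k$ such that
\[
\int_{K_k\cap B}|\nu_y-\iota_ke_{n+1}|\,d\HH^n(y)\to0 .
\]
For large $k$, balls which overlap give the same sign. So the same limit holds with $B(0,2)$ in place of $B$.

Let $N_k$ be the union of the two sets $\{\pm\iota_kw_{n+1}>0\}\setminus\Omega_k^\pm$, and let $m_k=\HH^n|_{\Gamma_k\cap B(0,2)}$. It follows that
\[
\int_{N_k}\sigma_1*m_k=\int\HH^n(N_k\cap S(y,1))\,dm_k(y)\to0 .
\]
For $|w|<1/4$ and small $t$, polar coordinates around $w'$ give $m_k(\{y:\big||y-w|-1\big|<t\})\gtrsim t$. Hence $\sigma_1*m_k\gtrsim1$ almost everywhere in $B(0,1/4)$, and $|N_k\cap B(0,1/4)|\to0$. Since $r_k/r_{k+1}$ is bounded, $\iota_k$ is eventually constant, and the convergence extends to all scales.
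\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $x$ be a point as in Corollary \ref{L1}, with limit half-spaces $\{\pm w\cdot\nu>0\}$. By \eqref{mdc}, the cone $\{(w-x)\cdot\nu>a|w-x|\}$ contains no point of $\partial\Omega^+$ close to $x$. Its intersection with a small ball centred at $x$ is connected and meets $\Omega^+$, so it lies in $\Omega^+$. The same argument applies to $\Omega^-$. Thus $x$ is a tangent point.

For the converse, fix a small dimensional constant $a$. The tangent points are covered by countably many compact sets $K$ with the following property. After a rotation, there is $\rho>10\operatorname{diam}K$ such that
\[
\{w\in B(x,\rho):\pm(w_{n+1}-x_{n+1})>a|w'-x'|\}\subset\Omega^\pm\qquad\text{for }x\in K.
\]
Such a set lies in the graph of a compactly supported $a$-Lipschitz function $f$. Let $d=\dist(\cdot,\pi K)$. A point $w$ within $\rho/10$ of $K$ belongs to $\Omega^\pm$ if $\pm(w_{n+1}-f(w'))>2a\,d(w')$.

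Let $r=r_k<\rho/10$ and tile $\R^n$ by cubes $Q$ of side $r$. Let $L_Q$ be the best affine approximation to $f$ in $L^2(3Q)$. Then $g=|f-L_Q|+2ad$ is $Ca$-Lipschitz. For $x\in K$ over $Q$, we test \eqref{eps} with the hyperplane $P$ through $x$ which is parallel to the graph of $L_Q$.

A point $w\in S(x,r)$ counted in \eqref{eps} satisfies $\dist(w,P)\le g(w')+g(x')$. Suppose that $w$ lies on the meridian through the point $x+v\in P\cap S(x,r)$, at arc distance $s$ from it. Then $2s/\pi\le g(x'+v')+Cas+g(x')$. For $a$ small this gives
\[
\ve_n(x,r)\lesssim\frac1r\int\big(g(x'+v')+g(x')\big)\,dv,
\]
where $dv$ is normalised measure on $(P-x)\cap S(0,r)$. This sphere depends only on $Q$, so
\[
\int_{Q\cap\pi K}\ve_n((z,f(z)),r)^2\,dz\lesssim\frac1{r^2}\int_{3Q}|f-L_Q|^2+\frac1{r^2}\int_{3Q\cap\{d\le r\}}d^2 .
\]

Now sum over $Q$ and $k$, using $r_{k+1}\le r_k/2$. The first terms have a finite sum by Dorronsoro's estimate \cite{Do},
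\[
\int_0^\infty\!\!\int_{\R^n}\Big(\inf_{L\text{ affine}}\frac1{t^{n+2}}\int_{B(z,t)}|f-L|^2\Big)\,dz\,\frac{dt}t\lesssim\|\nabla f\|_2^2 .
\]
So do the second terms, since $\sum_{k:\,r_k\ge d}d^2/r_k^2\le2$ and the set $\{d\le\rho\}$ is bounded. Hence $\sum_k\ve_n(x,r_k)^2<\infty$ almost everywhere on $K$.
\end{proof}

\section{The counterexamples}\label{s:ex}

\subsection{The plane: proof of Theorem \ref{B}(i)}

We use a classical type of Cantor set; compare \cite[Chapter 9]{Ma1}. Let $(v_j)$ be a dense sequence in the unit circle. Start from the closed unit disc. At stage $j\ge1$, replace each disc by $2^j$ equal discs which have disjoint interiors, are centred on its diameter in the direction $v_j$, and cover that diameter. Let $\rho_j$ be their radius, so that $\rho_j=2^{-j}\rho_{j-1}$, and let $E$ be the limit set.

Give each disc a mass equal to its radius. A ball of radius $t\in[\rho_j,\rho_{j-1})$ meets $\lesssim t/\rho_j$ discs of stage $j$. So the limit measure has linear growth, and $0<\HH^1(E)<\infty$.

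We claim that
\begin{equation}\label{null}
|g(E\cap U)|=0\qquad\text{for every open set }U\text{ and every real }g\in C^1(U).
\end{equation}
Let $D\subset U$ be a disc of the construction on which $|\nabla g-p|\le\eta$, for some vector $p$. Choose a later stage $j$ with $|p\cdot v_j|+2^{-j}|p|\le\eta$. On the part of $E$ inside one disc of stage $j-1$ in $D$, the oscillation of $g$ is $\lesssim\eta\rho_{j-1}$. Hence $|g(E\cap D)|\lesssim\eta\operatorname{rad}(D)$. Any disc of the construction in $U$ can be split into such discs $D$, with $\eta$ arbitrarily small and the same total radius. This proves \eqref{null}. In particular all orthogonal projections of $E$ are null, so $E$ is purely unrectifiable.

Let $U^\pm$ be the union of the half-circles $S^\pm(x,r_k;e_2)$ over all $x\in E$ and all $k$. These sets are $\sigma$-compact. Put $\Omega^+=U^+\setminus U^-$ and $\Omega^-=U^-\setminus U^+$.

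Fix $x\in E$ and $k$. A point of $S^\pm(x,r_k;e_2)\setminus\Omega^\pm$ lies on a circle $S(y,r_l)$ with $y\in E\setminus\{x\}$. Where the two circles cross, the angular coordinate of each intersection point is locally a $C^1$ function of $y$. Where they are tangent, the common point is $x\pm r_k(y-x)/|y-x|$, again a $C^1$ function of $y$. By \eqref{null}, all these points form a set of length zero. So $\ve_1(x,r_k)=0$. \qed

\subsection{Sparse radii: proof of Theorem \ref{B}(ii)}

Choose $k_1<k_2<\cdots$ with $r_{k_j}/r_{k_j+1}\ge4^j$, and put $s_j=(r_{k_j}r_{k_j+1})^{1/2}$. Then $s_{j+1}\le r_{k_j+1}\le2^{-j}s_j$ and $r_{k_j}\ge2^js_j$. Let $\Omega^\pm$ be the two sides of the graph of
\[
f(z)=\sum_js_j\sin(z_1/s_j),\qquad z\in\R^n .
\]
Let $x$ lie on the graph, and let $k_j<k\le k_{j+1}$. We linearise the first $j$ terms at $x'$. This shows that over $B(x',r_k)$ the graph is within $C(r_k^2/s_j+s_{j+1})$ of a hyperplane through $x$. Hence
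\[
\ve_n(x,r_k)\lesssim r_k/s_j+s_{j+1}/r_k .
\]
The sum over these $k$ is $\lesssim2^{-j}$, so $\sum_k\ve_n(x,r_k)<\infty$.

Suppose that the graph is rectifiable. Then countably many $C^1$ hypersurfaces cover it up to a null set. The points where their tangent planes are vertical have null projection. So $f$ agrees with a $C^1$ function on a compact set $A$ of positive measure.

Put $u_j=\pi s_je_1$, where $\pi$ is now the number. Uniformly in $z$,
\[
f(z+u_j)+f(z-u_j)-2f(z)=-4s_j\sin(z_1/s_j)+o(s_j).
\]
The left side is $o(s_j)$, uniformly on the set $A_j=A\cap(A+u_j)\cap(A-u_j)$. So $\sin(z_1/s_j)\to0$ uniformly on $A_j$, which forces $|A_j|\to0$. But $|A_j|\to|A|>0$, a contradiction. \qed

\subsection{Radii depending on the point: proof of Theorem \ref{B}(iii)}

Let $\rho$ be small, and start from the closed unit ball. Inside each ball of radius $\rho^k$ place $N\approx\rho^{-n-1}$ disjoint closed balls of radius $20\rho^{k+1}$, always in the same pattern. The concentric balls of radius $\rho^{k+1}$ form the next generation. The limit set $E$ has dimension $\log N/\log(1/\rho)$, which exceeds $s$ when $\rho$ is small.

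To a ball of the construction with centre $c$ and radius $\rho^k$, attach the shell $\{\rho^k<|w-c|<20\rho^k\}$. These shells are pairwise disjoint. In this shell let $\Omega^+$ and $\Omega^-$ be the inside and the outside of $S(p,12\rho^k)$, where $p=c+5\rho^ke_1$.

For $x\in E$ in this ball, define $r=r_k(x)$ by $r^2=144\rho^{2k}-|x-p|^2$. Then $10\rho^k\le r\le12\rho^k$, and $S(x,r)$ lies in the shell. For $w\in S(x,r)$,
\[
|w-p|^2=144\rho^{2k}+2(w-x)\cdot(x-p).
\]
So $\Omega^\pm$ split $S(x,r)$ into two hemispheres, and $\ve_n(x,r)=0$. \qed

\end{document}
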